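\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\ep}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\title{The rate of convergence of the Tutte embedding\\ of the mated-CRT map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
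\maketitle

\begin{abstract}
Gwynne, Miller and Sheffield showed that the Tutte embedding of the $n$-vertex mated-CRT map converges in probability to $\gamma$-Liouville quantum gravity decorated by space-filling SLE. Their argument gives no rate. We prove that for every $\gamma\in(0,2)$ the convergence is almost sure, with uniform error at most $n^{-\xi_*+o(1)}$, where
\[
\xi_*=\min\Big\{\frac{2}{(2+\gamma)^2},\ \frac{\gamma^2}{4-\gamma^2}\Big\}.
\]
For $\gamma\ge\gamma_*\approx0.8812$ this exponent is sharp, and it is also the exponent of the longest edge of the embedding. The proof is a renormalization argument for discrete holomorphic functions on the cells of the SLE.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and main results}

Random planar maps, drawn in the plane by a discrete analog of a conformal map, are expected to converge to Liouville quantum gravity (LQG). The first theorem of this kind \cite[Theorem 1.1]{GMS21} concerns the Tutte embedding of the mated-CRT map. This paper is about the speed of that convergence. We begin by recalling the model.

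Fix $\gamma\in(0,2)$. Let $(L,R)$ be a Brownian excursion of unit duration in the first quadrant from $(0,0)$ to $(1,0)$, with correlation $-\cos(\pi\gamma^2/4)$. The \textbf{mated-CRT map} $\mathcal M_n$ has vertex set $\frac1n\Z\cap(0,1]$. Writing $I_x=[x-\frac1n,x]$, we join $x<x'$ when
\[
\inf_{I_x}L\vee\inf_{I_{x'}}L\le\inf_{[x,x'-1/n]}L
\]
or the same holds for $R$. The edge is doubled if both hold and $x,x'$ are not consecutive. This gives a triangulation whose boundary vertices $y_1<\dots<y_k$ are those $y$ with $\inf_{I_y}L\le\inf_{[y,1]}L$.

Let $\mathbf t$ be an independent uniform time. Let $\mathfrak p_j$ be the probability that random walk on $\mathcal M_n$ from $\lceil n\mathbf t\rceil/n$ first reaches the boundary in $\{y_1,\dots,y_j\}$. The \textbf{Tutte embedding} $\phi_n$ sends $y_j$ to $e^{2\pi i\mathfrak p_j}$ and is discrete harmonic at interior vertices. Let $\mu_n$ give mass $1/n$ to the image of each vertex.

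By mating of trees \cite{DMS21,AG21}, $(L,R)$ determines a quantum disk $(\D,h,1)$ of unit area and boundary length, together with an independent space-filling SLE$_{16/\gamma^2}$ loop $\eta$ based at $1$. The loop is parameterized by the area measure $\mu=\mu_h$ and visits $\partial\D$ in counterclockwise order. We normalize so that $\eta(\mathbf t)=0$. Then $\mathcal M_n$ is the adjacency graph of the \textbf{cells} $\eta(I_x)$, and its boundary vertices are the cells which meet $\partial\D$ \cite[Proposition 2.2]{GMS21}. Set
\[
D_n=\sup_{t\in(0,1]}\big|\phi_n(\lceil nt\rceil/n)-\eta(t)\big| .
\]
It is proved in \cite{GMS21} that $D_n\to0$ in probability. Let $d_\infty$ be the $\infty$-Wasserstein distance, which dominates the Prokhorov distance, and put
\[
\xi_1=\frac2{(2+\gamma)^2},\qquad \xi_2=\frac{\gamma^2}{4-\gamma^2},\qquad \xi_*=\xi_1\wedge\xi_2 .
\]
We have $\xi_*=\xi_1$ exactly when $\gamma\ge\gamma_*$, where $\gamma_*\approx0.8812$ solves $\gamma^3+2\gamma^2+2\gamma=4$.

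\begin{thm}\label{thm-main}
For every $\gamma\in(0,2)$, almost surely, as $n\to\infty$,
\[
n^{-\xi_1-o(1)}\le d_\infty(\mu_n,\mu)\le D_n\le n^{-\xi_*+o(1)} .
\]
If $\gamma\ge\gamma_*$, then almost surely $D_n$, $d_\infty(\mu_n,\mu)$ and the length of the longest edge of the Tutte embedding are all equal to $n^{-2/(2+\gamma)^2+o(1)}$.
\end{thm}

The lower bound holds for the uniform measure on any $n$ points. So for $\gamma\ge\gamma_*$, a range which contains $1,\sqrt{4/3},\sqrt2,\sqrt{8/3}$ and $\sqrt3$, no embedding has a better exponent than the Tutte embedding. For $\gamma<\gamma_*$ our two bounds do not match. We expect the upper bound to be the correct one; see Section~\ref{sec-ext}.

\subsection{From the embedding to a homogenization estimate}

We measure how far the discrete holomorphic functions on the cells in a ball are from holomorphic functions. Theorem~\ref{thm-hom} bounds this error in terms of the field $h$. Section~\ref{sec-main} deduces Theorem~\ref{thm-main} from that bound, and Section~\ref{sec-hom} proves it.

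The proof attaches to each ball a $2\times2$ matrix $X$ which plays the role of a Beltrami coefficient. To first order, the error in a large ball is a singular integral of the matrices of smaller balls. Their fluctuations average out, and balancing this gain against the thin points of $h$ gives $\xi_1$. Their conditional mean has two parts. The isotropic part is asymptotically a harmonic function for the circle average process, and so is constant. The anisotropic part is proportional to $e^{2ih^{\IG}/\chi}$, where $h^{\IG}$ is the field which generates $\eta$. It decays only as fast as this direction field winds, and this gives $\xi_2$.

\subsection{Related works}

The closest earlier results are \cite{GMS21}, which rests on the ergodic theorem of \cite{GMS22}, and \cite{GMS19}. The latter proves energy and H\"older estimates, and bounds the longest edge of a variant of the Tutte embedding by a non-explicit power of $n$. It does not bound the distance to the limit. We use both \cite{GMS21} and \cite{GMS19} to start our renormalization.

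Later work on mated-CRT maps treats the time parameterization of the walk \cite{BG22} and the Smith embedding \cite{BGS25}. Convergence to LQG is now also known for uniform triangulations under the Cardy embedding \cite{HS23}. Recent preprints establish it for tree-weighted maps under the Tutte embedding \cite{Hol26} and under circle packing and uniformization \cite{HY26}, and for FK-weighted maps under uniformization \cite{OAI26}. To our knowledge, no rate was previously known for the convergence of a discrete conformal embedding to LQG.

Several ideas come from quantitative homogenization, whose theorems do not apply directly to an environment that is neither stationary nor uniformly elliptic. Optimal rates in the classical setting go back to \cite{GO11}. The use of approximate additivity follows \cite{AKM17}, and $X$ is an analog of the homogenization commutator of \cite{DGO20}. The compactness argument is in the spirit of \cite{AL87}, and isolated bad regions are tolerated as in \cite{BZ07}.

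\section{Preliminaries}

\subsection{Basic notation}

We write $B_r=B_r(0)$, and $kB$ for the ball concentric with $B$ with $k$ times its radius. The essential supremum of $|f|$ on $B$ is $\|f\|_B$, and $a\lesssim b$ means $a\le Cb$ for a constant $C$. Let
\[
Q=\frac2\gamma+\frac\gamma2,\qquad\chi=\frac2\gamma-\frac\gamma2,\qquad\Psi(\lambda)=\gamma Q\lambda+\frac{\gamma^2\lambda^2}2 .
\]
Direct computation gives
\begin{equation}\label{eq-exp}
\frac1{\gamma\xi_1}=Q+2,\qquad\Psi(2/\gamma)=2Q+2,\qquad\Psi(\xi_1)<1,\qquad\Psi(\xi_2)=\frac2{\chi^2}.
\end{equation}

\subsection{Space-filling SLE and its cells}

Space-filling SLE is a function of a Gaussian free field (GFF) $h^{\IG}$ \cite{MS17}. In the plane, $h^{\IG}$ is a whole-plane GFF modulo $2\pi\chi$. For the loop, it has constant boundary data once the domain is mapped to the half-plane with the root at $\infty$. Given an independent GFF-like field $h$, we cut $\eta$ into cells of $\mu_h$-mass $\ep$. We use the following known facts.

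\begin{itemize}
\item[(F1)] The cells are the vertices of a triangulation. Its edges are the common boundary arcs and its faces are the points where three such arcs meet, so it can be read locally from the segments of $\eta$ \cite[Section 1.2]{GMS19}. The cells meeting a connected subset of the domain span a connected subgraph \cite[proof of Proposition 3.1]{GMS21}.
\item[(F2)] The unordered collection of segments traced by $\eta$ in a relatively open set is determined by $h^{\IG}$ in any neighborhood of its closure \cite[Section 2.1]{GMS19}, \cite[Section 2.2]{AG21}. This rule commutes with translation and scaling. It commutes with rotation by an angle $\varphi$ if $\chi\varphi$ is added to the field.
\item[(F3)] In the plane, for fixed $\zeta>0$, every segment of $\eta$ in $B_4$ of diameter at least $d$ contains a ball of radius $d^{1+\zeta}$, except with probability $O(d^k)$ for every $k$ \cite[Proposition 3.4 and Remark 3.9]{GHM20}.
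\item[(F4)] If $h$ is a whole-plane GFF with average zero on $\partial B_4$, then $\E[\mu_h(B_\rho(z))^{-\lambda}]\lesssim\rho^{-\Psi(\lambda)}$ for each $\lambda>0$ and all $B_\rho(z)\subset B_3$ \cite[Lemma 4.5]{DS11}.
\item[(F5)] Let $h$ be a $\gamma$-quantum cone in its circle average embedding, and let $\ep=1/n\to0$. The quenched law of random walk on the cells converges in probability to Brownian motion modulo parameterization, locally uniformly in the starting point \cite[Theorem 3.4]{GMS21}. Moreover, there is a constant $A_0$ such that for each ball $U\subset B_{1/2}$, with probability tending to one \cite[Sections 2.4 and 3.1]{GMS19},
\begin{equation}\label{eq-lln}
\Sigma(U):=\sum_{\text{cells }H\text{ meeting }U}\deg(H)\diam(H)^2\le A_0\area(U).
\end{equation}
\end{itemize}

\subsection{The data of a ball}

The \textbf{level} of $B=B_r(z)$ is
\[
s(B)=\gamma h_{4r}(z)+\gamma Q\log r-\log\ep,
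\]
where $h_{4r}(z)$ is the circle average. Let $\theta(B)\in\R/2\pi\chi\Z$ be the average of $h^{\IG}$ on $\partial(4B)$. Let $H_B=(h_B,h_B^{\IG})$ be the two fields on $4B$, minus these averages, transported to $B_4$. We call $(s(B),\theta(B),H_B)$ the \textbf{data} of $B$. After rescaling $B$ to $B_1$, cells have $\mu_{h_B}$-mass $e^{-s(B)}$.

In the \textbf{standard setting at level $s$}, $h$ is a whole-plane GFF with $h_4(0)=0$, $\eta$ is a whole-plane curve, $\ep=e^{-s}$, and there is a cut at the time when $\eta$ hits $10$. If $4B\subset B_4$, the three components of the data of $B$ are then independent. The angle $\theta(B)$ is uniform, and the law of $H_B$ does not depend on $B$. The variable $s(B)-s$ is Gaussian with mean $-\gamma Qt$ and variance $\gamma^2t$, where $t=\log(1/r)$. Let $P_t$ be the semigroup of this Brownian motion with drift. It multiplies the function $e^{-\lambda s}$ by $e^{t\Psi(\lambda)}$.

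For a function $\Phi$ of the data, $\|\Phi\|_{q,s}$ is its $L^q$ norm with the level fixed at $s$ and $(\theta,H)$ distributed as above. Let $\cG(B)$ be the $\sigma$-algebra of both fields outside $4B$.

\begin{lem}\label{lem-mix}
Fix $q\ge3$. In the standard setting, let $B'=e^tB$ with $e^t\ge q$ and $4B'\subset B_4$. Let $\Phi$ be a function of the data of $B$, and set $\varphi(s)=\|\Phi\|_{2,s}$, $\Phi'=\E[\Phi\mid\cG(B')]$ and $\Phi''=\E[\Phi\mid s(B'),\theta(B')]$. Then
\[
|\Phi''|\lesssim P_t\varphi(s(B')),\qquad
\E\big[|\Phi'-\Phi''|^q\bigm|s(B'),\theta(B')\big]^{1/q}\lesssim e^{-t}P_t\varphi(s(B')).
\]
\end{lem}

\begin{proof}
Expand the fields in angular Fourier series about the center. In the logarithm of the radius, the circle averages are Brownian motions, and the $k$th modes are independent stationary Ornstein--Uhlenbeck processes of rate $k$. Fix $s(B'),\theta(B')$ and average $\Phi$ over $s(B),\theta(B)$. The conditional density of $\theta(B)$ is bounded, so we get a function of $H_B$ with $L^2$ norm $\lesssim P_t\varphi(s(B'))$ and mean $\Phi''$. Conditioning it on the modes on $\partial(4B')$ applies the second quantization of an operator of norm $e^{-t}$. By Nelson's hypercontractivity theorem \cite{Nel73} and the spectral gap, this maps centered functions from $L^2$ to $L^q$ with norm at most $\sqrt{q-1}\,e^{-t}$.
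\end{proof}

\subsection{The positions of the cuts}

The data of $B$ do not determine its cells, because the cuts depend on mass far away. For each excursion of $\eta$ in $3B$ which meets $\overline{2B}$, call the part between its first and last visits to $\overline{2B}$ a \textbf{core}. The \textbf{phase} of a core, an element of $\R/\Z$, is its starting time relative to the cuts, in units of $\ep$. The next lemma is a quantitative form of \cite[Lemma 3.3]{GMS21}.

Let $B^1,\dots,B^m$ be balls such that the $4B^j$ are disjoint and $h$ has the Markov property of the GFF in each $4B^j$. Suppose that time is split into two intervals by a rule depending only on the unparameterized curve, with $\eta$ outside the $4B^j$ at their endpoints. Suppose that in each interval the cuts lie at masses $\ep,2\ep,\dots$ from one endpoint, its \emph{anchor}. Let $\mathcal F$ be generated by $h^{\IG}$, by $h$ outside the annuli $3B^j\setminus2B^j$, and by the mass parameterizations of all the cores.

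\begin{lem}\label{lem-phase}
For each integer $k\ge2$ there is a function $Z_k$ of $(\theta,H)$, with all moments finite in the standard setting, such that the conditional law of the phases given $\mathcal F$ is within total variation distance
\[
\sum_j\E\big[1\wedge e^{-ks(B^j)}Z_k(B^j)\bigm|\mathcal F\big]
\]
of the law of independent uniform variables.
\end{lem}

\begin{proof}
Condition on $h^{\IG}$. Immediately before and after each core of a ball $B$ of radius $r$, the curve crosses the annulus $3B\setminus2B$. In each crossing choose a disk of radius $\varrho r$ inside the annulus. By (F3) this can be done so that $1/\varrho$ has all moments. The disks are disjoint from each other and from the cores, so there are $O(\varrho^{-2})$ of them.

For each core take the disk on the side of its anchor, and place in it a rescaled copy $\varphi\ge0$ of a fixed bump function of unit Dirichlet norm. Write $h=h'+\sum_\varphi x_\varphi\varphi$, with the $x_\varphi$ standard Gaussians independent of each other and of $h'$. Note that $\mathcal F\subset\sigma(h',h^{\IG})$.

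In units of $\ep$, the mass of a disk is $m(x_\varphi)$, where $m(x)=\ep^{-1}\int_{\rm disk}e^{\gamma x\varphi}d\mu_{h'}$. We have $0<m^{(j)}\lesssim m'$ for each $j\ge1$, and $m'(x)\ge e^{-C|x|}m'(0)$. Integrating by parts $k$ times against the Gaussian density gives
\[
\big|\E[e^{2\pi ilm(x_\varphi)}\mid h',h^{\IG}]\big|\lesssim(|l|\,m'(0))^{-k},\qquad l\in\Z\setminus\{0\}.
\]
So $m(x_\varphi)$ modulo $1$ is within $Cm'(0)^{-k}$ of uniform in total variation. Given $h'$, the phase of a core is $\pm m(x_\varphi)$ plus a function of the Gaussians of cores nearer to its anchor. Hence these errors add.

Finally, $m'(0)=\gamma e^{s(B)}\int\varphi\,d\mu_{h_B-x_\varphi\varphi}$ in rescaled coordinates. Let $Z_k$ be a constant times the sum, over all the disks of $B$, of the $(-k)$th powers of these integrals. It has all moments by (F4).
\end{proof}

A \textbf{local variable} $Y(B)$ is a function of $s(B)$, $h_B|_{B_2}$, and the rescaled parameterized cores with their phases. Its average $\overline Y$ over independent uniform phases is a function of the data, and is $\mathcal F$-measurable. We write $\P_s$, $\E_s$ and $\|\cdot\|_{q,s}$ for the law in which the level is $s$ and the phases are independent and uniform. Two consequences will be used repeatedly.

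First, in the standard setting at level $s$, for a bounded number of balls of fixed radius, the expected error in Lemma~\ref{lem-phase} is $O(e^{-ks})$ for every $k$. Second, by the Cameron--Martin theorem,
\begin{equation}\label{eq-cm}
\text{the law of the cut cores under $\P_{s+y}$ has an $L^2$-bounded density with respect to $\P_s$,}
\end{equation}
uniformly in $s$ and in bounded $y$.

\subsection{Discrete holomorphic functions}

Real functions $u$ on vertices and $v$ on faces are \textbf{conjugate} in $B$ if
\[
u(e^+)-u(e^-)=v(\text{face left of }e)-v(\text{face right of }e)
\]
for each oriented edge $e$ incident to a cell meeting $B$. Then $u$ is harmonic on the map and $v$ on its dual. So for a circle in $B$, the extrema of $u$ and $v$ inside it are attained on the cells meeting the circle, respectively on the faces incident to those cells.

Divide the time interval of each cell $x$ into $\deg(x)$ equal parts. Match them to the corners at $x$ in counterclockwise order, starting from the edge to the preceding cell. This makes both $u$ and $v$ piecewise constant functions on the plane. For $\tau\in\C\setminus\R$, let $\cO_\tau(B)$ be the real vector space of functions $u+\tau v$ on $B$ with $u,v$ conjugate in $B$. It contains the complex constants.

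Call $B=B_r(z)$ \textbf{fine} if all cells meeting $\frac32B$ have diameter at most $r/100$. By (F3), (F4) and a union bound,
\begin{equation}\label{eq-fine}
\P_s[B_1\text{ is not fine}]=O(e^{-ks})\quad\text{for every }k.
\end{equation}
For fine $B$ define
\[
\cE_\tau(B)=\sup_{\substack{f\in\cO_\tau(B)\\ \|f\|_B\le1}}\ \inf_{g\text{ holomorphic on }\frac12B}\|f-g\|_{\frac12B},
\qquad
\cA_\tau(B)=1\wedge\max_{a\in\{1,i\}}\inf_{f\in\cO_\tau(B)}\frac{\|f-a\,\mathrm{id}\|_B}r .
\]
Otherwise set $\cE_\tau=\cA_\tau=1$. These are functions of the cut cores, by (F1).

Fix $0<\xi<\xi_*$ and $\alpha\in(\xi/\xi_1,1)$. Define the weight
\[
W(B)=\sup\big\{(r'/r)^\alpha e^{-\xi s(B')}:\ B'=B\text{ or }4B'\subset B\big\},
\]
where $r'$ is the radius of $B'$. Then $W(B)=e^{-\xi s(B)}W^\circ(h_B)$ with $W^\circ\ge1$, and
\begin{equation}\label{eq-W}
W^\circ\in L^{p_0},\qquad p_0:=2/(\gamma\xi)>8 .
\end{equation}
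Indeed, a $\rho$-net of balls of radius $\rho$ contributes $O(\rho^{\alpha p_0-2-\Psi(2/\gamma)})$ to the $p_0$th moment, and this exponent is positive by \eqref{eq-exp}. The oscillation of circle averages between net points and between dyadic radii has uniform Gaussian tails, and is absorbed by H\"older's inequality.

\begin{thm}\label{thm-hom}
For $\xi,\alpha$ as above and every $p<\infty$, there is $\tau\in\C\setminus\R$ such that
\[
\sup_{s\in\R}\|\cE_\tau/W\|_{p,s}<\infty .
\]
\end{thm}

\section{Proofs of main results}\label{sec-main}

In this section we deduce Theorem~\ref{thm-main} from Theorem~\ref{thm-hom}. We first transfer the estimate to the disk, and then solve the Dirichlet problem deterministically.

\subsection{Comparing the disk with the standard setting}

Until Section~\ref{sec-finish} we use a different embedding of the disk. Sample two more boundary points from quantum length, and send the three marked points to the cube roots of unity. Let $\hat h$ be a free-boundary GFF whose boundary average is an independent standard Gaussian, plus $-\gamma\log|1-z^3|$. By \cite{Cer21}, the law of $h$ is obtained from that of $\hat h$ by weighting by a positive continuous function of the boundary average, and conditioning on the area and the boundary length.

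Let $O$ be a small neighborhood of $i$ or of $-i$. Write $\hat h=h'+x_1\varphi_1+x_2\varphi_2$ as in Lemma~\ref{lem-phase}, where the bumps have disjoint supports in $O$ and only $\varphi_2$ is nonzero on $\partial\D$. Given $h'$, the pair (area, length) is a diffeomorphic function of $(x_1,x_2)$. Its density is continuous and bounded by $C(\int\varphi_1d\mu_{h'}\int\varphi_2d\nu_{h'})^{-1}$, where $\nu$ is quantum length, and this bound is integrable. So the conditioning only reweights the law of $h'$, and
\begin{equation}\label{eq-ac}
\text{the law of $h|_{\D\setminus O}$ is absolutely continuous with respect to that of $\hat h|_{\D\setminus O}$.}
\end{equation}

For a large constant $K$, fix a family of \textbf{Whitney balls} $B=B_r(z)$, with $r=(1-|z|)/K$, which has bounded overlap and is such that the balls $\frac18B$ cover $\D$. There are $O(1/r)$ of them with radius in $[r,2r]$.

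\begin{lem}\label{lem-transfer}
Fix $\lambda\ge0$ and $\zeta>0$, and let $K$ be large enough. If $\Phi\ge0$ is a function of the data with $\|\Phi\|_{2,s}\le e^{-\lambda s}$ for all $s$, then for the fields $(\hat h,h^{\IG})$ on $\D$ and every Whitney ball,
\[
\E\,\Phi(B)\lesssim\ep^\lambda r^{-\gamma Q\lambda-\gamma^2\lambda^2-\zeta}.
\]
\end{lem}

\begin{proof}
Condition on $\cG(B')$, where $B'=\frac K8B$. Let $a_k$ be the vector of normalized $k$th Fourier modes of the two fields on $\partial(4B')$. By Mehler's formula, the conditional law of $H_B$ has a density $J$ with respect to its standard law, with $\|J\|_2^2\lesssim\exp\sum_{k\ge1}(8/K)^{2k}|a_k|^2$. As in Lemma~\ref{lem-mix}, Cauchy--Schwarz gives $\E[\Phi\mid\cG(B')]\lesssim\|J\|_2e^{-\lambda s(B')}$.

The $a_k$ are Gaussian with uniformly bounded means and variances. So any given moment of $\|J\|_2$ is uniformly bounded once $K$ is large. The average of $\hat h$ on $\partial(4B')$ has mean at least $-C$ and variance at most $2\log(1/r)+C$. H\"older's inequality completes the proof.
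\end{proof}

\subsection{Regularity of the cells in the disk}

For $\gamma>\sqrt2$ the next lemma is contained in \cite[Proposition 4.1]{DM25}. We give an argument for all $\gamma$.

\begin{lem}\label{lem-ball}
For each $\zeta>0$, almost surely every segment of the loop $\eta$ of small enough diameter $d$ contains a ball of radius $d^{1+\zeta}$.
\end{lem}

\begin{proof}
By (F3), Lemma~\ref{lem-transfer} with $\lambda=0$, and Borel--Cantelli, this holds for segments contained in a Whitney ball. Since $\zeta$ is arbitrary, it suffices to show that a segment of small diameter $d$ reaches distance $\gtrsim\ell:=d^{1+\zeta}$ from $\partial\D$.

Straighten $\partial\D\setminus\{1\}$ by the logarithm, so that $h^{\IG}$ has constant boundary data. Along an arc of length $d/10$ place $m\asymp d^{-\zeta}$ disjoint half-disks of radius $\ell$. Call the one centered at $x$ \emph{blocked} if no segment of $\eta$ crosses the rectangle $[x-\frac\ell2,x+\frac\ell2]\times[0,a\ell]$ lengthwise. By (F2), this depends on the field in the concentric half-disk of radius $\frac34\ell$. For the loop in the half-plane it has positive probability if the constant $a$ is small, since $\eta$ is continuous and does not trace the boundary.

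Condition on the field outside the half-disks. Sum the Dirichlet energies of its harmonic extensions over the concentric half-disks of radius $\frac45\ell$. This sum is a Gaussian quadratic form of trace $O(m)$ and operator norm at most $1$, so it is $O(m)$ except with probability $e^{-m}$. In that case half of the energies are bounded. By Cameron--Martin, those half-disks are blocked independently, with probability bounded below. So some half-disk is blocked except with probability $O(e^{-cm})$. A union bound over $O(1/d)$ arcs and dyadic $d$ finishes the proof.
\end{proof}

\begin{prop}\label{prop-reg}
Let $0<\xi_0<\xi_*$ and $\zeta>0$, and set $\delta=n^{-\xi_0}$ and $\Lambda=n^\zeta$. There are $K$ and $\tau$ such that almost surely, for all large $n$, the cells of $\mathcal M_n$ satisfy:
\begin{itemize}
\item[(a)] $r\,\cE_\tau(B)\le\delta$ for every Whitney ball $B=B_r(z)$;
\item[(b)] every cell has diameter at most $\delta$;
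\item[(c)] for every set $S$, the sum $\Sigma(S)$ of \eqref{eq-lln} is at most $\Lambda$ times the area of the $\delta$-neighborhood of $S$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $\xi\in(\xi_0,\xi_*)$, $\alpha\in(\xi/\xi_1,1)$, $0<\zeta'<(\xi-\xi_0)\wedge(1-\alpha)$, and $p>4/\zeta'$. Take $\tau$ from Theorem~\ref{thm-hom}.

\medskip\noindent\textbf{Proof of (a).} Fix $\omega\in\{i,-i\}$. Since $\eta$ visits $\partial\D$ in order, only countably many boundary points are visited twice. By conformal invariance, a.s.\ $\omega$ is visited once. Work first with $\hat h$ and $\ep=1/n$. Anchor the cuts at the start of $\eta$ before this visit, and at the end of $\eta$ after it.

By \eqref{eq-W}, Lemma~\ref{lem-transfer} applies to $W^{p_0/2}$ with $\lambda=1/\gamma$. For $\ep=1$ it gives
\begin{equation}\label{eq-sumW}
\sum_B\E\big[(r^\alpha W(B))^{p_0/2}\big]\lesssim\sum_{r\text{ dyadic}}r^{\alpha/(\gamma\xi)-Q-2-\zeta''}<\infty
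\end{equation}
if $\zeta''$ is small. As $W$ is proportional to $\ep^\xi$, almost surely $\sup_Br^\alpha W(B)=O(n^{-\xi})$.

Next, Theorem~\ref{thm-hom} and Lemma~\ref{lem-transfer} with $\lambda=0$ give $\E[(\cE_\tau/W)^{p/2}(B)]\lesssim1/r$ for independent uniform phases. Since $\cE_\tau/W\le e^{\xi s(B)}$, Lemma~\ref{lem-phase} with $k\ge\xi p/2$ shows that using the true phases adds at most $\E[1+Z_k(B)]\lesssim1/r$. By Borel--Cantelli, $\cE_\tau(B)\le(n/r)^{\zeta'}W(B)$ for all $B$ and all large $n$. This proves (a) for $\hat h$.

For $h$, the total mass is a multiple of $1/n$, so our cutting rule gives the cells of $\mathcal M_n$. As $O$ shrinks to $\omega$, the probability that $\eta$ stays in $B_{1/10}(\omega)$ between its first and last visits to $O$ tends to one. On this event, the cut cores of any $B$ with $3B\cap B_{1/10}(\omega)=\emptyset$ are the same function of $\eta$ and the field outside $O$ in both models. Apply \eqref{eq-ac} with both choices of $\omega$.

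\medskip\noindent\textbf{Proof of (b).} By (F4), the computations \eqref{eq-W} and \eqref{eq-sumW} also apply to the weight $\sup_{B_\rho(y)\subset B}(\rho/r)^\alpha\mu(B_\rho(y))^{-\xi}$. With \eqref{eq-ac}, this shows that every ball of radius $\rho$ in $\D$ has mass at least a random constant times $\rho^{1/\xi}$. Now use Lemma~\ref{lem-ball}.

\medskip\noindent\textbf{Proof of (c).} By Lemma~\ref{lem-ball}, cells of diameter at least $n^{-2}$ have $\diam^2\le n^{o(1)}\area$. The smaller cells contribute $O(n^{-3})$ to $\Sigma(S)$. So it suffices to show that the maximal degree is $n^{o(1)}$.

By the Markov property of the excursion, its increments on $[\frac1n,1-\frac1n]$ have density at most $n^C$ with respect to those of unconditioned Brownian motion. Estimates with superpolynomially small failure probability therefore transfer. Applying this at dyadic scales shows that for each $a>0$, almost surely $L$ oscillates by at most $n^{-1/2+a}$ on every $I_x$ for large $n$.

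A later $L$-neighbor of $x$ is then an interval in which $L$ sets a new minimum since time $x$, before it has fallen by $n^{-1/2+a}$. For unconditioned Brownian motion, a new minimum is followed within time $1/n$ by a fall of $n^{-1/2}$ with probability bounded below. So there are at most $n^{2a}$ such intervals, except with superpolynomially small probability. The same applies to earlier neighbors and to $R$.
\end{proof}

\subsection{The Dirichlet problem}

Assume (a)--(c) with $12\zeta<\xi_0$, and put $\delta_j=\delta\Lambda^{4j}$ for $j=1,2,3$. Let $w$ be either the constant $1$ or $w(z)=\sum_{i=1}^2(\delta_3+|z-a_i|)^{-1}$ with $a_1,a_2\in\partial\D$. The second weight will let us treat discontinuous boundary data without loss in the exponent.

\begin{prop}\label{prop-dir}
Let $F$ be real and harmonic on $\overline\D$, with $|\nabla F|\lesssim w$. Let $u$ be harmonic at the interior vertices of $\mathcal M_n$, with $|u-F|\lesssim\delta_3w$ on the boundary cells. For large $n$, $|u-F|\lesssim\delta_3w\log n$ on all of $\overline\D$.
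\end{prop}

\begin{proof}
Let $M=\delta_3\vee\sup|u-F|/w$. The weight $w$ varies by a bounded factor on Whitney balls and on balls of radius $O(\delta_3)$.

\medskip\noindent\emph{Step 1: the interior.} By planarity, $u$ has a conjugate $v$ on the inner faces. Put $f=u+\tau v$. Summing increments gives the crude bound $\osc f\lesssim n^2M$. Consider Whitney balls with $r\gtrsim\delta_1$. On them, $\osc_Bu\lesssim(r+M)w$.

The oscillation of a holomorphic function on $\frac14B$ is bounded by a constant times that of any fixed nonzero real-linear projection of it on $\frac12B$. So (a) gives
\[
\osc_{\frac14B}f\lesssim\osc_Bu+(\delta/r)\osc_Bf .
\]
Each $B$ is covered by boundedly many balls $\frac14B'$, and $\delta/r\lesssim\Lambda^{-4}$. Iterating $O(1/\zeta)$ times removes the crude bound and leaves $\osc_Bf\lesssim(r+M)w$. By (a) again, $u$ is within $O((\delta/r)(r+M)w)=O(M\Lambda^{-4}w)$ of a harmonic function on $\frac12B$. A partition of unity now gives a smooth function $\tilde u$ on $\overline{B_{1-\delta_1}}$ with
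\begin{equation}\label{eq-smooth}
|\tilde u-u|+(1-|z|)^2|\Delta\tilde u|\lesssim M\Lambda^{-4}w .
\end{equation}

\medskip\noindent\emph{Step 2: the boundary layer.} Let $j\in\{1,2\}$, and let $I$ be a boundary arc of length $\delta_{j+1}$ with center $y_0$. We claim that
\begin{equation}\label{eq-layer}
\frac1{|I|}\int_I\ \sup_{[(1-\delta_j)y,\,y]}|u-F|\ |dy|\lesssim(\delta_3+M\Lambda^{-1})\,w(y_0),
\end{equation}
where the supremum takes account of every cell meeting the radial segment.

On $B_{10\delta_{j+1}}(y_0)$, consider $U=(|u-F(y_0)|-C\delta_3w(y_0))_+$. It is $O(Mw(y_0))$, it is subharmonic at interior vertices, and for large $C$ it vanishes at boundary vertices. Hence for a cutoff function $\varphi$ we have the Caccioppoli inequality $\sum_e|\nabla(\varphi U)|^2\le\sup U^2\sum_e|\nabla\varphi|^2$. By (c), the energy of $U$ in $B_{3\delta_{j+1}}(y_0)$ is $O(\Lambda M^2w(y_0)^2)$.

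The cells meeting a radial segment are connected to a boundary vertex through such cells, by (F1). So the average over $I$ of the supremum of $U$ is at most a constant times
\[
\frac1{\delta_{j+1}}\sum_{H}\diam(H)\sum_{e\ni H}|\nabla U(e)|
\lesssim\frac{(\Lambda\delta_j\delta_{j+1})^{1/2}}{\delta_{j+1}}\,\Lambda^{1/2}Mw(y_0)=\Lambda^{-1}Mw(y_0).
\]
Here $H$ ranges over the cells meeting one of the segments, and we used Cauchy--Schwarz and (c). This proves \eqref{eq-layer}.

\medskip\noindent\emph{Step 3: Green's formula.} The Poisson kernel $P$ and Green's function $G$ of $B_{1-\delta_1}$ satisfy
\[
\int P(z,y)w(y)\,|dy|\lesssim w(z)\log n,\qquad\int\frac{G(z,y)w(y)}{(1-|y|)^2}\,dy\lesssim w(z)\log^2n .
\]
For $w=1$ this is a radial computation. For a summand $(\delta_3+|\cdot-a|)^{-1}$, we may assume $|z-a|\ge\delta_3$. Where $|y-a|\ge|z-a|/2$, its value at $y$ is at most twice its value at $z$. Elsewhere $P\lesssim1/|z-a|$ and $G\lesssim(1-|y|)/|z-a|$, and integrating gives the bounds.

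If $|z|\le1-\delta_2/2$, then $P(z,\cdot)$ varies by a bounded factor on arcs of length $\delta_2$. Apply Green's formula to $\tilde u-F$, using \eqref{eq-smooth} and \eqref{eq-layer} with $j=1$. For such $z$ we obtain
\begin{equation}\label{eq-absorb}
|u-F|(z)\lesssim(\delta_3+M\Lambda^{-1})\,w(z)\log n .
\end{equation}

\medskip\noindent\emph{Step 4: the remaining points.} Let $|z|>1-\delta_2$. By \eqref{eq-layer} with $j=2$, on each side of $z$, within distance $O(\delta_3)$, there is a radial segment of length $\delta_2$ on which \eqref{eq-absorb} holds. These segments, $\partial B_{1-\delta_2}$ and $\partial\D$ enclose a region on which $F$ varies by $O(\delta_3w)$. The maximum principle extends \eqref{eq-absorb} to $z$. Thus $M\lesssim(\delta_3+M\Lambda^{-1})\log n$, and so $M\lesssim\delta_3\log n$.
\end{proof}

\subsection{The rate of convergence}\label{sec-finish}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
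\textbf{Upper bound.} Let $\Theta$ be the automorphism of $\D$ which fixes $1$ and sends $\eta(\mathbf t)$ to $0$. It does not depend on $n$, and constants may now depend on it. Choose $t_j\in I_{y_j}$ with $a_j=\eta(t_j)\in\partial\D$.

Let $u$ be the probability of first reaching the boundary in $\{y_1,\dots,y_j\}$. Let $F(z)$ be the harmonic measure of the arc $\eta([0,t_j])\cap\partial\D$ seen from $(1-\delta_3)z$. These satisfy the hypotheses of Proposition~\ref{prop-dir} with the weight centered at $1$ and $a_j$, uniformly in $j$. Evaluating at $\eta(\mathbf t)$ gives
\[
\max_j|e^{2\pi i\mathfrak p_j}-\Theta(a_j)|\lesssim\delta_3\log n .
\]
Now apply Proposition~\ref{prop-dir} with $w=1$ to the real and imaginary parts of $\Theta$ and of the discrete harmonic extension of $y_j\mapsto\Theta(a_j)$. By the maximum principle, that extension is within $O(\delta_3\log n)$ of $\phi_n$. Hence $D_n\lesssim n^{-\xi_0+12\zeta}\log n$. Let $\zeta\downarrow0$ and $\xi_0\uparrow\xi_*$. Coupling $\mu_n$ and $\mu$ through a uniform time gives $d_\infty(\mu_n,\mu)\le D_n$.

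\medskip\noindent\textbf{Lower bound.} Return to the normalization $\eta(\mathbf t)=0$, and fix $a\in(0,2)$. Near a point $z$ sampled from its multiplicative chaos measure of parameter $-a$, a GFF looks like a GFF plus $a\log|\cdot-z|$ \cite[Section 3.3]{DS11}. With \eqref{eq-ac}, it follows that almost surely some $z\in\D$ satisfies
\begin{equation}\label{eq-thin}
\mu(B_\rho(z))=\rho^{\gamma(Q+a)+o(1)}\quad\text{as }\rho\to0 .
\end{equation}
If $d_\infty(\mu_n,\mu)<\rho$, then $\mu_n$ has an atom in $B_\rho(z)$, because $\mu$ has full support. Hence $\mu(B_{2\rho}(z))\ge1/n$. Let $a\uparrow2$ and use \eqref{eq-exp}.

\medskip\noindent\textbf{The longest edge.} Adjacent cells intersect, so every edge has length at most $2D_n$. Now let $\gamma\ge\gamma_*$ and $\zeta>0$. Take $\rho=n^{-\xi_0}$ with $\xi_0<\xi_1$ close to $\xi_1$, and take $a$ close to $2$. Since $D_n=o(\rho)$, \eqref{eq-thin} shows that at most $n\mu(B_{2\rho}(z))\le n^\zeta$ vertices are mapped into $B_\rho(z)$. So this ball contains a disk of radius $\gtrsim\rho n^{-\zeta/2}$ free of vertices. The boundary polygon winds once around its center, which therefore lies in the image of a triangle. That triangle has a side of length $\gtrsim\rho n^{-\zeta/2}$.
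\end{proof}

\section{The homogenization estimate}\label{sec-hom}

We now prove Theorem~\ref{thm-hom}. We may assume that $p\ge8$ and $4/p<1-\alpha$. The starting point is a qualitative statement, which is derived from (F5) in Appendix~\ref{sec-qual}.

\begin{prop}\label{prop-qual}
There are deterministic $\tau_0(s)$ in a compact subset of $\C\setminus\R$ such that $\E_s[\cE_{\tau_0(s)}+\cA_{\tau_0(s)}]\to0$ as $s\to\infty$.
\end{prop}

All parameters $\tau$ below lie in a fixed compact neighborhood $\cK\subset\C\setminus\R$ of that set.

\subsection{The response matrix of a ball}

Let $\psi$ be a smooth radial probability density supported in $B_{1/4}$, and let $f_r=f*r^{-2}\psi(\cdot/r)$. This convolution fixes holomorphic functions. So for $B$ of radius $r$ and $f\in\cO_\tau(B)$,
\begin{equation}\label{eq-moll}
|f-f_r|+r|\db f_r|\lesssim\cE_\tau(B)\osc_Bf\qquad\text{on }\tfrac14B,
\end{equation}
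away from the null set where $f$ is discontinuous.

Both $\cE_\tau$ and $\cA_\tau$ are uniformly Lipschitz in $\tau\in\cK$. Conversely, there is $c_0>0$ such that whenever $\cA_{\tau_0}(B)\le c_0$,
\begin{equation}\label{eq-uniq}
|\tau-\tau'|\lesssim\cE_\tau(B)+\cE_{\tau'}(B),\qquad|\tau-\tau_0|\lesssim\cE_\tau(B)+\cA_{\tau_0}(B).
\end{equation}
To see this, choose $u+\tau_0v$ close to the identity. At the center of $B$ we then have $|\db v_r|\gtrsim1$, while $\db(u+\tau v)_r=O(\cE_\tau)$ and $\db(u+\tau_0v)_r=O(\cA_{\tau_0})$. Subtracting gives \eqref{eq-uniq}.

\begin{lem}\label{lem-X}
For each $\tau$ there is a local variable $X(B)$, with values in the real-linear maps $\C\to\C$, such that $|X|\lesssim\cE_\tau$ and
\begin{equation}\label{eq-X}
|\db f_r(z)-X(B)a|\lesssim\cE_\tau(B)\,r^{-1}\|f-\ell\|_B
\end{equation}
for $B=B_r(z)$, all $f\in\cO_\tau(B)$, and all complex affine $\ell$ with derivative $a$. Moreover, for some functions $\beta$ and $\beta'$,
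\begin{equation}\label{eq-spin}
\E_s[Xa\mid\theta]=\beta(s)\bar a+\beta'(s)e^{2i\theta/\chi}a .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq-moll}, $|\db f_r(z)|\lesssim\cE_\tau\cdot(r^{-1}\|f-\ell\|_B+|a|)$. So $\db f_r(z)$ is a bounded real-linear function of $(f-\ell,a)$ on a subspace of $L^\infty(B)\oplus\C$. Extend it by Hahn--Banach and restrict to the second summand. This gives a map satisfying \eqref{eq-X} with a fixed constant. Let $X$ be the unique such map of least Hilbert--Schmidt norm. If $B$ is not fine, take $X=0$, which satisfies \eqref{eq-X} since $\cE_\tau=1$.

Rotating the configuration by $\varphi$ replaces $X$ by $a\mapsto e^{i\varphi}X(e^{i\varphi}a)$. It also shifts $\theta$ by $\chi\varphi$ and preserves the law of $H_B$. This gives \eqref{eq-spin}.
\end{proof}

The next two lemmas are deterministic. In them $r$ is small, and we abbreviate $\cE(z)=\cE_\tau(B_r(z))$ and $X(z)=X(B_r(z))$.

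\begin{lem}[Additivity]\label{lem-add}
If $\cA_\tau(B_1)<r^2$, then
\[
\Big|X(B_1)-\int\psi(z)X(z)\,dz\Big|\lesssim r\,\cE_\tau(B_1)+r\int_{B_{1/4}}\cE(z)\,dz .
\]
\end{lem}

\begin{proof}
For $a\in\{1,i\}$ take $f\in\cO_\tau(B_1)$ within $r^2$ of $z\mapsto az$. By \eqref{eq-X}, $\db f_1(0)=X(B_1)a+O(r^2\cE_\tau(B_1))$ and $\db f_r(z)=X(z)a+O(r\cE(z))$. Also $\db f_1(0)-\int\psi\,\db f_r=-\int(f-f_r)\db\psi$, and $|f-f_r|(z)\lesssim r\cE(z)$ by \eqref{eq-moll}.
\end{proof}

Let $\mathcal Z=\frac r{10}\Z^2\cap B_{0.9}$, and call $z\in\mathcal Z$ \emph{bad} if $\cE(z)>r^3$. Write $T_\rho\varphi(z)=\frac1\pi\int_{B_\rho}\frac{\varphi(y)}{z-y}dy$, so that $\db T_\rho\varphi=\varphi$ on $B_\rho$.

\begin{lem}[One step]\label{lem-step}
Suppose that $B_1$ is fine and that any two bad points are within distance $20pr$. For $|\beta|\le\frac12$, put $\tau'=(\tau-\beta\bar\tau)/(1-\beta)$ and $Y(z)a=X(z)a-\beta\bar a$. Then
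\begin{equation}\label{eq-step}
\cE_{\tau'}(B_1)\lesssim r|\beta|+r\max_{\mathcal Z}\cE+r^{1-2/p}\|\cE\|_{L^p(B_{0.6})}+\sup_g\|T_{0.6}(Yg)\|_{B_{1/2}},
\end{equation}
where $g$ ranges over holomorphic functions bounded by $1$ on $B_{0.7}$. The constant does not depend on $r$.
\end{lem}

\begin{proof}
Let $f\in\cO_\tau(B_1)$ with $\|f\|_{B_1}\le1$. Let $z_0$ be a bad point, or $0$ if there is none. If $|z_0|\ge0.8$, set $\rho=0.75$ and $\Omega=0$. Otherwise set $\rho=0.85$ and let $\Omega$ be the oscillation of $f$ on $B_{30pr}(z_0)$. The function $g=f_r-T_\rho\db f_r$ is holomorphic on $B_\rho$. By \eqref{eq-moll},
\[
|f-g|(z)\lesssim r^2+\frac{\Omega r}{r+|z-z_0|}\qquad\text{on }B_\rho .
\]
In particular $g$ is bounded.

In the second case, apply the maximum principle for $u$ and $v$ on the circle $|z-z_0|=Ar$, where $A\ge60p$. Cells meeting this circle have diameter at most $r/100$, since the nearby points of $\mathcal Z$ are not bad. We get $\Omega\le C(Ar+\Omega/A)$, with $C$ independent of $A$. A large fixed $A$ gives $\Omega\lesssim r$. So in both cases
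\begin{equation}\label{eq-fg}
|f-g|(z)\lesssim\frac{r^2}{r+|z-z_0|}\qquad\text{on }B_{0.75}.
\end{equation}

Thus $f$ oscillates by $O(r)$ on balls of radius $r$ in $B_{0.7}$, and \eqref{eq-moll} gives $|f-f_r|\lesssim r\max_{\mathcal Z}\cE$ on $B_{0.6}$. Apply \eqref{eq-X} with $\ell$ the first-order Taylor polynomial of $g$ at $y\in B_{0.6}$. By \eqref{eq-fg},
\[
\db(f_r-\beta\bar g)(y)=Y(y)g'(y)+O\Big(\frac{r\,\cE(y)}{r+|y-z_0|}\Big).
\]
By H\"older's inequality, $T_{0.6}$ of the error term is $O(r^{1-2/p}\|\cE\|_{L^p(B_{0.6})})$. Also $|\beta||f-g|\lesssim r|\beta|$. So $f-\beta\bar f$ is within the right side of \eqref{eq-step} of a holomorphic function on $B_{1/2}$. Finally, $f\mapsto(f-\beta\bar f)/(1-\beta)$ maps $\cO_\tau$ onto $\cO_{\tau'}$ and changes norms by a bounded factor.
\end{proof}

\subsection{Contraction}

Since $W$ has heavy tails, we need a weighted form of Rosenthal's inequality. We write $|c|$ for the Euclidean norm of a vector of coefficients.

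\begin{lem}\label{lem-ros}
Let $(Y_i,V_i)$ be finitely many independent pairs with $V_i>0$, and let $b>0$. Then
\[
\Big\|\frac{\sum_ic_i(Y_i-\E Y_i)}{b\vee\max_iV_i}\Big\|_p\lesssim|c|\max_i\big(\|Y_i/V_i\|_p+\|Y_i\|_2/b\big).
\]
\end{lem}

\begin{proof}
Normalize $b$, $|c|$ and the maximum on the right to be $1$. For $A=1,2,4,\dots$ let $Y_i^A=Y_i\1_{V_i\le A}$. On the event $A/2<1\vee\max V_i\le A$, the numerator equals
\[
\sum c_i(Y_i^A-\E Y_i^A)-\sum c_i\E[Y_i-Y_i^A].
\]
By Rosenthal's inequality, the first sum has $p$th moment $\lesssim1+\sum|c_i|^p\E|Y_i^A|^p$. The second sum is at most $x^{1/2}$ in absolute value, where $x=\sum\P[V_i>A]$, and the event has probability at most $e^{-x}$. Multiply by $A^{-p}$ and sum over $A$, using $\sum_AA^{-p}\1_{V_i\le A}\lesssim V_i^{-p}$.
\end{proof}

The following proposition says that a small bound on the error, valid at all levels, improves after an adjustment of $\tau$.

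\begin{prop}\label{prop-contr}
Suppose that $s_n\to\infty$, $\tau_n-\tau_0(s_n)\to0$, $N_n\ge1$, and $N_ne^{-\xi s_n}\le\delta_n\to0$. Put $V=\delta_n+N_nW$, and assume that
\begin{equation}\label{eq-hyp}
\|\cE_{\tau_n}/V\|_{p,s_n+y}\lesssim1+|y|\qquad\text{for all $n$ and all }y\in\R .
\end{equation}
Then along a subsequence there are $\tau_n'\in\cK$ with $\|\cE_{\tau_n'}/V\|_{p,s_n}\to0$.
\end{prop}

\begin{proof}
We use the parameter $\tau_n$ for $\cE$ and $X$. The radius $r$ is fixed while $n\to\infty$. Terms $o(1)$ may depend on $r$, but implicit constants do not. Since $V\ge\delta_n\ge e^{-\xi s_n}$, the errors from Lemma~\ref{lem-phase} and \eqref{eq-fine} remain $o(1)$ after division by $\delta_n^p$.

Put $b(y)=\delta_n+N_ne^{-\xi(s_n+y)}$, which is at most $\delta_n(1+e^{-\xi y})$. At level $s_n+y$ we have $b(y)\le V\le b(y)W^\circ$. So \eqref{eq-W} and \eqref{eq-hyp} give the first of the bounds
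\begin{equation}\label{eq-L4}
\|\cE\|_{4,s_n+y}\lesssim(1+|y|)b(y),\qquad P_t[(1+|\cdot|)b](y)\lesssim(1+t+|y|)e^{t\Psi(\xi)}b(y).
\end{equation}
The second is a Gaussian computation. By the definition of $W$,
\begin{equation}\label{eq-her}
V(B_\rho(z))\le\rho^{-\alpha}V(B_1)\qquad\text{if }B_{4\rho}(z)\subset B_1 .
\end{equation}

\medskip\noindent\emph{Step 1: the mean of $X$ is asymptotically constant.} Let $m_n(y)=\delta_n^{-1}\E_{s_n+y}X$ and $\Gamma(y)=(1+|y|)(1+e^{-\xi y})$, so that $|m_n|\lesssim\Gamma$. Fix $y$ and $r=e^{-t}$. By Proposition~\ref{prop-qual} and \eqref{eq-cm}, the hypothesis of Lemma~\ref{lem-add} holds with probability tending to one at level $s_n+y$. By the $L^4$ bound, its failure contributes $o(\delta_n)$ to expectations. Hence
\[
\limsup_n|m_n(y)-P_tm_n(y)|\lesssim(1+t)e^{-t(1-\Psi(\xi))}\Gamma(y).
\]

Pass to a subsequence along which $m_n/\Gamma$ converges weak-$*$ in $L^\infty$. Then each $P_tm_n$ converges pointwise. Since $\Psi(\xi)<1$, the display shows that $m_n$ converges pointwise to a limit $m$, and that $\sup|P_tm-m|/\Gamma\to0$ as $t\to\infty$. By the semigroup property, $P_tm=m$ for all $t$. So $m$ is a combination of $1$ and $e^{2Qy/\gamma}$, and the bound $|m|\lesssim\Gamma$ forces it to be constant.

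By \eqref{eq-spin}, $\delta_nm$ is a map $a\mapsto\beta_n\bar a$, with $|\beta_n|\lesssim\delta_n$. Define $\tau_n'$ and $Y$ from $\beta_n$ as in Lemma~\ref{lem-step}. Then $\tau_n'\in\cK$ for large $n$.

\medskip\noindent\emph{Step 2: conditional means.} From now on, work in the standard setting at level $s_n$. Take $r=(2p)^{-J}/16$ and $\rho_j=(2p)^jr$ for $0\le j\le J$. For $z\in B_{0.6}$ let $Y_0(z)=Y(z)$, and for $j\ge1$ let
\[
Y_j(z)=\E[\overline Y(z)\mid\cG(B_{\rho_j}(z))],\qquad y_j(z)=s(B_{\rho_j}(z))-s_n .
\]
Apply Lemma~\ref{lem-mix} with $q=2p$ and $e^t=\rho_j/r$. The increment of $\theta$ is Gaussian with variance $t$. So by \eqref{eq-spin}, the term $\Phi''$ in that lemma is $\delta_nP_t(m_n-m)(y_j)$, plus a term of size at most $e^{-2t/\chi^2}P_t|\beta'|(s_n+y_j)$. By \eqref{eq-L4} and dominated convergence,
\begin{equation}\label{eq-cond}
\Big\|\frac{Y_j(z)}{b(y_j(z))}\Big\|_{2p}\lesssim\epsilon_j:=\Big(\frac r{\rho_j}\Big)^{c_1}\log\frac1r+o(1),\qquad c_1=\Big(1\wedge\frac2{\chi^2}\Big)-\Psi(\xi).
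\end{equation}
We have $c_1>0$ by \eqref{eq-exp}. This is the only use of the assumption $\xi<\xi_2$.

\medskip\noindent\emph{Step 3: cancellation at each scale.} Let $1\le j\le J$, and let $z_i\in B_{0.6}$ be points at mutual distance at least $9\rho_j$. We claim that
\begin{equation}\label{eq-canc}
\Big\|\frac{\sum_ic_i(Y_{j-1}-Y_j)(z_i)}{V(B_1)}\Big\|_p\lesssim\rho_j^{-\alpha-2/p}\epsilon_j|c| .
\end{equation}
Put $b_*=\max_ib(y_j(z_i))$. It is measurable with respect to each $\cG(B_{\rho_j}(z_i))$, and $b_*\le\rho_j^{-\alpha}V(B_1)$.

Suppose $j\ge2$. By the Markov property, $(Y_{j-1}-Y_j)(z_i)$ depends only on the fields in $\overline{B_{4\rho_j}(z_i)}$, and it has mean zero given the fields outside. So these variables, divided by $b_*$, are martingale differences. Their $L^p$ norms are $O(\epsilon_j)$, by \eqref{eq-cond} and because $b(y_{j-1})/b(y_j)$ has bounded moments. Burkholder's inequality gives \eqref{eq-canc}.

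Suppose $j=1$. Bound $V(B_1)$ below by $r^\alpha(b_*\vee\max_iV_i)$, where $V_i=V(B_r(z_i))$. By Lemma~\ref{lem-phase}, we may then take the phases of the balls $B_r(z_i)$ to be independent and uniform. Given the fields outside all the $B_{4\rho_1}(z_i)$, the pairs $(Y_0(z_i),V_i)$ are independent, and $Y_0(z_i)$ has mean $Y_1(z_i)$. Apply Lemma~\ref{lem-ros} conditionally, with $b=b_*$. Each of the two conditional norms on its right side has $L^p$ norm $O(\log\frac1r)$. For the first this is \eqref{eq-hyp}. For the second it is Lemma~\ref{lem-mix} applied to $\overline{|Y|^2}$, together with \eqref{eq-L4}. The maximum over $O(r^{-2})$ indices costs a factor $r^{-2/p}$. This proves \eqref{eq-canc}.

\medskip\noindent\emph{Step 4: the singular integral.} Choose $\nu\in(\frac2p,1-\alpha-\frac2p)$, and let $q=2/(1+\nu)\in(1,2)$. Let $\varphi$ be deterministic and supported in $B_{0.6}$. Write $\int\varphi\,(Y_{j-1}-Y_j)$ as an integral over shifts of the lattice $9\rho_j\Z^2$, and note that
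\[
\int_{[0,9\rho_j)^2}\Big(\sum_{z\in x+9\rho_j\Z^2}|\varphi(z)|^2\Big)^{1/2}dx\lesssim\rho_j^{1-\nu}\|\varphi\|_{L^q}.
\]
Sum \eqref{eq-canc} over $j$, and use \eqref{eq-cond} for the remaining term $Y_J$. Both $c_1$ and $1-\nu-\alpha-2/p$ are positive, so for some $c>0$,
\[
\Big\|V(B_1)^{-1}\int\varphi\,Y\Big\|_p\lesssim(r^c+o(1))\|\varphi\|_{L^q}.
\]

The kernels $\varphi_{z,k}(y)=y^k\1_{B_{0.6}}(y)/(z-y)$ satisfy $\|\varphi_{z,k}\|_{L^q}\lesssim0.6^k$ and $\|\varphi_{z,k}-\varphi_{z',k}\|_{L^q}\lesssim0.6^k|z-z'|^\nu$. The same holds with $\bar y^k$ in place of $y^k$. As $\nu p>2$, Kolmogorov's criterion bounds the supremum over $z$. The Taylor coefficients of each $g$ in \eqref{eq-step} are at most $0.7^{-k}$. Hence the last term of \eqref{eq-step}, divided by $V(B_1)$, has $L^p$ norm $\lesssim r^c+o(1)$.

By \eqref{eq-hyp} and \eqref{eq-her}, the other three terms of \eqref{eq-step}, divided by $V(B_1)$, have $L^p$ norm $\lesssim r^{1-\alpha-2/p}\log\frac1r+o(1)$.

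\medskip\noindent\emph{Step 5: two distant bad points.} Let $z,z'\in\mathcal Z$ with $|z-z'|>20pr$. Let $\Phi_z$ be the phase average of $V^{-p/2}\1_{\cE>r^3}$ for the ball $B_r(z)$. By \eqref{eq-her} and Lemma~\ref{lem-phase},
\begin{align*}
\E\big[V(B_1)^{-p}\1_{z,z'\text{ bad}}\big]&\le r^{-\alpha p}\,\E[\Phi_z\Phi_{z'}]+o(1)\\
&\le r^{-\alpha p}\,\big\|\E[\Phi_z\mid\cG(B_{2pr}(z))]\big\|_3\,\|\Phi_{z'}\|_{3/2}+o(1).
\end{align*}
By \eqref{eq-hyp}, $V^{-p/2}\1_{\cE>r^3}$ has $L^2$ norm at most $C_r(1+|y|)^{p/2}$ at level $s_n+y$. So the first norm is bounded in $n$, by Lemma~\ref{lem-mix}. By H\"older's inequality, the second is at most $C_r\P[\cE>r^3]^{1/6}$, which tends to zero by \eqref{eq-L4}. There are finitely many pairs $z,z'$, and $\cE_{\tau_n'}\le1$. So the event on which Lemma~\ref{lem-step} does not apply contributes $o(1)$.

Altogether $\limsup_n\|\cE_{\tau_n'}/V\|_{p,s_n}\lesssim r^c$ for some $c>0$. The sequence $\tau_n'$ does not depend on $r$, so we may let $r\to0$.
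\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hom}]
For $\iota\in(0,1)$, let $N_\iota(s)=\min_{\tau\in\cK}\|\cE_\tau/(W+\iota)\|_{p,s}$, with minimizer $\tau_\iota(s)$. Let $N_\iota=1\vee\sup_sN_\iota(s)$, which is at most $1/\iota$. By \eqref{eq-W}, $\|\cE_{\tau_\iota(s)}\|_{2,s}\lesssim N_\iota(e^{-\xi s}+\iota)$. We claim that
\begin{equation}\label{eq-lip}
|\tau_\iota(s)-\tau_\iota(s')|\lesssim N_\iota(e^{-\xi s}+\iota)\qquad\text{if }|s-s'|\le1 .
\end{equation}
This is trivial for $s$ bounded above. For large $s$, Proposition~\ref{prop-qual} gives $\cA_{\tau_0(s)}\le c_0$ with $\P_s$-probability at least $\frac12$. Take the expectation of \eqref{eq-uniq} on that event and use \eqref{eq-cm}.

Suppose that $N_n:=N_{\iota_n}\to\infty$ for some $\iota_n\to0$. Choose $s_n$ with $N_{\iota_n}(s_n)\ge N_n/2$. Since $N_\iota(s)\le e^{\xi s}$, we have $s_n\to\infty$. Put $\tau_n=\tau_{\iota_n}(s_n)$ and $\delta_n=N_n(e^{-\xi s_n}+\iota_n)$. Testing the minimum with $\tau_0(s_n)$ gives
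\[
\delta_n\le2\|\cE_{\tau_0(s_n)}\|_{p,s_n}\to0 .
\]
Then $\tau_n-\tau_0(s_n)\to0$ by \eqref{eq-uniq}. Summing \eqref{eq-lip} gives $|\tau_{\iota_n}(s_n+y)-\tau_n|\lesssim(1+|y|)V$ at level $s_n+y$. Since $N_n(W+\iota_n)\le V$ and $\cE_\tau$ is Lipschitz in $\tau$, hypothesis \eqref{eq-hyp} holds. At level $s_n$ we also have $V\le2N_n(W+\iota_n)$. So Proposition~\ref{prop-contr} gives $N_{\iota_n}(s_n)=o(N_n)$ along a subsequence, a contradiction.

Thus $N_\iota$ is bounded. Letting $\iota\to0$, compactness and Fatou's lemma give $\tau(s)\in\cK$ with $\sup_s\|\cE_{\tau(s)}/W\|_{p,s}<\infty$. Now \eqref{eq-lip} holds with $\iota=0$, so $\tau(s)$ converges to some $\tau$, with $|\tau(s)-\tau|\lesssim e^{-\xi s}\le W$. This $\tau$ has the required property.
\end{proof}

\section{Possible extensions}\label{sec-ext}

\noindent\textbf{The exponent for small $\gamma$.} We conjecture that $D_n=n^{-\gamma^2/(4-\gamma^2)+o(1)}$ for $\gamma<\gamma_*$. The heuristic is that Lemma~\ref{lem-add} suggests $\beta'\approx e^{-2t/\chi^2}P_t\beta'$ for the anisotropic coefficient in \eqref{eq-spin}. The decaying solutions of this equation are the multiples of $e^{-\xi_2s}$. A matching lower bound would require showing that the multiple is not zero. It depends on the microscopic structure of the map, and we have not been able to determine it.

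\medskip\noindent\textbf{Other statements and models.} Proposition~\ref{prop-dir} gives a rate for the exit distribution of the walk. We have not given a rate for its whole path. Section~\ref{sec-hom} uses little about the spaces $\cO_\tau$ beyond linearity, locality, symmetry, the maximum principle and Proposition~\ref{prop-qual}. It may therefore adapt to the Riemann uniformization of the mated-CRT map.

\appendix

\section{Qualitative convergence of conjugate pairs}\label{sec-qual}

\begin{proof}[Proof of Proposition~\ref{prop-qual}]
Apply (F5) in a ball $B$ with $4B\subset B_{1/2}\setminus\{0\}$. By Lemma~\ref{lem-phase}, local absolute continuity of the fields on $3B$, and \eqref{eq-cm}, the following hold in probability in the standard setting as $s\to\infty$. The cells near $B_{4/3}$ shrink to points. For each rational ball in $B_{4/3}$, the bound \eqref{eq-lln} holds, and the exit distribution of the walk converges to harmonic measure, uniformly in the starting point. In Steps 1 and 2 we fix a deterministic sequence of configurations with these properties, and pass to subsequences freely.

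\medskip\noindent\emph{Step 1: compactness.} Let $(u_n,v_n)$ be conjugate in a ball. The two functions have the same Dirichlet energy. If either is bounded, Caccioppoli's inequality and \eqref{eq-lln} bound this energy on compact subsets.

By (F1), the oscillation of either function over the cells meeting a circle is at most the sum of $|\nabla u_n|$ over the edges incident to those cells. Average over radii in $[\rho,2\rho]$, and use Cauchy--Schwarz, \eqref{eq-lln} and the maximum principle. For fixed $\rho$ and large $n$ this gives
\begin{equation}\label{eq-CL}
(\osc_{B_\rho(z)}u_n+\osc_{B_\rho(z)}v_n)^2\lesssim\text{energy in }B_{3\rho}(z)\setminus B_{\rho/2}(z).
\end{equation}
Among $k$ dyadic scales, one such annulus has energy $O(1/k)$. So, after subtracting constants, $(u_n,v_n)$ has continuous locally uniform subsequential limits $(u,v)$. The oscillation of either of $u,v$ bounds that of the other on compact subsets, with a deterministic constant.

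By the convergence of exit distributions, $u$ is harmonic. Every harmonic polynomial arises as such a $u$ on $B_{6/5}$: solve the discrete Dirichlet problem in $B_{5/4}$ and take a conjugate, which exists by planarity.

\medskip\noindent\emph{Step 2: the Cauchy--Riemann equations.} This is a div--curl argument. Take two convergent pairs, with limits $(u,v)$ and $(u',v')$, and a test function $\varphi$. Place each vertex at a point of its cell and draw edges straight. Let $\varphi(e)$ and $u_n(e)$ denote averages over the endpoints of $e$. Since $u_n'$ is harmonic,
\begin{align*}
\sum_e\varphi(e)\nabla u_n\nabla u_n'&=-\sum_eu_n(e)\nabla\varphi\,\nabla u_n'
=-\sum_e\Big(\int_eu\,d\varphi\Big)\nabla u_n'+o(1)\\
&=-\sum_{\text{faces }T}v_n'(T)\int_Tdu\wedge d\varphi+o(1).
\end{align*}
The error is controlled by \eqref{eq-lln} and the energy bound. The oriented straight triangles $T$ have bounded total area, by \eqref{eq-lln}. They form a chain with no boundary in our ball, so they cover it with a constant signed multiplicity, which we may take to be a fixed integer $k$. The limit is therefore $-k\int v'\,du\wedge d\varphi$. Here $k\ne0$, since otherwise all energies would tend to zero, and \eqref{eq-CL} would make every $u$ constant.

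The left side is symmetric in the two pairs, so $du\wedge dv'=du'\wedge dv$ as distributions. Let $v_1,v_2$ be limiting conjugates of the coordinates $x,y$. Taking $u'=x$ and $u'=y$ gives
\[
\begin{pmatrix}\partial_yv\\-\partial_xv\end{pmatrix}=S\,\nabla u,\qquad S=\begin{pmatrix}\partial_yv_1&-\partial_xv_1\\ \partial_yv_2&-\partial_xv_2\end{pmatrix}.
\]
Taking $u=x$ shows that $S$ is symmetric. Also $\operatorname{div}(S\nabla u)=0$ for every harmonic polynomial $u$. Those of degree one and two force $S=\sigma I$ for a constant $\sigma$. By Step 1, $C_0^{-1}\le|\sigma|\le C_0$ for a deterministic $C_0$.

Hence $u+iv/\sigma$ is holomorphic for every limit pair, and both $z$ and $iz$ arise in this way. We conclude that the minimum of $\cE_{i/\sigma}+\cA_{i/\sigma}$ over $C_0^{-1}\le|\sigma|\le C_0$ tends to zero in probability as $s\to\infty$.

\medskip\noindent\emph{Step 3: $\sigma$ is concentrated.} Let $\sigma(B)$ be the least minimizer for $B$, a bounded local variable. The estimate \eqref{eq-uniq} is valid on any compact set of parameters. It shows that $\sigma(B)-\sigma(B_1)\to0$ in probability for each fixed ball $B\subset B_1$. By Lemma~\ref{lem-phase}, for fixed small $r$,
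\[
\operatorname{Var}\sigma(B_1)=\operatorname{Cov}\big(\overline\sigma(B_r),\overline\sigma(B_{1/20}(\tfrac12))\big)+o(1)
\lesssim\operatorname{Var}\big(\E[\overline\sigma(B_r)\mid\cG(B_{1/20})]\big)^{1/2}+o(1).
\]
Let $e^t=1/(20r)$. By Lemma~\ref{lem-mix}, the conditional expectation is within $O(e^{-t})$ in $L^2$ of a function of $s(B_{1/20})$ and $\theta(B_{1/20})$. That function is a Gaussian smoothing, with variance of order $t$, of a bounded function. So it is $O(t^{-1/2})$-Lipschitz, uniformly in $s$. Letting $s\to\infty$ and then $r\to0$ gives $\operatorname{Var}\sigma(B_1)\to0$. Take $\tau_0(s)=i/\sigma_s$, where $\sigma_s$ is the least median of $\sigma(B_1)$.
\end{proof}

\begin{thebibliography}{AKM17}

\bibitem[AG21]{AG21} M. Ang and E. Gwynne. Liouville quantum gravity surfaces with boundary as matings of trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

\bibitem[AKM17]{AKM17} S. Armstrong, T. Kuusi and J.-C. Mourrat. The additive structure of elliptic homogenization. \emph{Invent. Math.} 208, 2017.

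\bibitem[AL87]{AL87} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.

\bibitem[BG22]{BG22} N. Berestycki and E. Gwynne. Random walks on mated-CRT planar maps and Liouville Brownian motion. \emph{Comm. Math. Phys.} 395, 2022.

\bibitem[BGS25]{BGS25} F. Bertacco, E. Gwynne and S. Sheffield. Scaling limits of planar maps under the Smith embedding. \emph{Ann. Probab.} 53, 2025.

\bibitem[BZ07]{BZ07} E. Bolthausen and O. Zeitouni. Multiscale analysis of exit distributions for random walks in random environments. \emph{Probab. Theory Related Fields} 138, 2007.

\bibitem[Cer21]{Cer21} B. Cercl\'e. Unit boundary length quantum disk: a study of two different perspectives and their equivalence. \emph{ESAIM Probab. Stat.} 25, 2021.

\bibitem[DGO20]{DGO20} M. Duerinckx, A. Gloria and F. Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} 377, 2020.

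\bibitem[DM25]{DM25} C. Doherty and J. Miller. The square summability of the CLE complementary component diameters. arXiv:2509.19204, 2025.

\bibitem[DMS21]{DMS21} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.

\bibitem[DS11]{DS11} B. Duplantier and S. Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185, 2011.

\bibitem[GHM20]{GHM20} E. Gwynne, N. Holden and J. Miller. An almost sure KPZ relation for SLE and Brownian motion. \emph{Ann. Probab.} 48, 2020.

\bibitem[GMS19]{GMS19} E. Gwynne, J. Miller and S. Sheffield. Harmonic functions on mated-CRT maps. \emph{Electron. J. Probab.} 24, 2019.

\bibitem[GMS21]{GMS21} E. Gwynne, J. Miller and S. Sheffield. The Tutte embedding of the mated-CRT map converges to Liouville quantum gravity. \emph{Ann. Probab.} 49, 2021. arXiv:1705.11161.

\bibitem[GMS22]{GMS22} E. Gwynne, J. Miller and S. Sheffield. An invariance principle for ergodic scale-free random environments. \emph{Acta Math.} 228, 2022.

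\bibitem[GO11]{GO11} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.

\bibitem[Hol26]{Hol26} N. Holden. The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10501, 2026.

\bibitem[HS23]{HS23} N. Holden and X. Sun. Convergence of uniform triangulations under the Cardy embedding. \emph{Acta Math.} 230, 2023.

\bibitem[HY26]{HY26} N. Holden and P. Yu. The circle packing and Riemann uniformization embedding of the tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10505, 2026.

\bibitem[MS17]{MS17} J. Miller and S. Sheffield. Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees. \emph{Probab. Theory Related Fields} 169, 2017.

\bibitem[Nel73]{Nel73} E. Nelson. The free Markoff field. \emph{J. Funct. Anal.} 12, 1973.

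\bibitem[OAI26]{OAI26} OpenAI. Canonical conformal limits of subcritical FK planar maps. Preprint, \texttt{github.com/openai/math}, 2026.

\end{thebibliography}

\end{document}
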